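\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sF}{\mathcal{F}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}

\begin{document}
\title[Effective Iitaka fibrations without the DCC]{Effective Iitaka fibrations without the descending chain condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

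\begin{abstract}
Let $(X,B)$ be a projective klt pair such that $B$ is big and $K_X+B$ is numerically equivalent to a pseudo-effective Cartier divisor $N$. We prove that a multiple of $N$ depending only on $\dim X$ defines the Iitaka fibration, with no assumption on the coefficients of $B$. As consequences we obtain gap theorems for pseudo-effective thresholds and for log discrepancies of cones.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $(X,B)$ be a complex projective klt pair and let $N$ be a Cartier divisor with $N\sim_\Q K_X+B$. If $\kappa(N)\geq 0$, then $|mN|$ defines the Iitaka fibration for all sufficiently divisible $m$. A basic problem of birational geometry is to decide on what data $m$ depends.

When $N$ is nef and $B$ is big, Koll\'ar's effective base point free theorem \cite{Kol93} shows that $m$ depends only on $\dim X$. When $N$ is not nef, the usual approach is to assume that the coefficients of $B$ lie in a fixed set satisfying the descending chain condition (DCC). This is the setting of the Effective Log Iitaka Fibration Conjecture \cite[1.2]{HX15}. That conjecture was proved for pairs of log general type in \cite{HMX14}, and by Hacon and Xu \cite{HX15} when $B$ is big on the general Iitaka fiber. It has recently been settled in general, see \cite{OAI26a} and \cite[1.2]{HLS26}. There are two other results of this kind for big divisors. Birkar and Zhang \cite{BZ16} allow $B$ to have a nef summand of bounded Cartier index, and Birkar \cite{Bir23a} treats nef and big Weil divisors on $\epsilon$-lc varieties.

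These theorems do not apply to a general adjoint divisor, for instance to $K_X+L$ where $X$ is smooth and $L$ is a big line bundle with $\mathcal J(\|L\|)=\mathcal O_X$. Here there is no control on the coefficients of $B\sim_\Q L$. On the minimal model one loses control of both the Cartier index and the log discrepancies. In this paper we show that the dimension nevertheless suffices.

\begin{thm}\label{t-big}
Fix $n\in\mathbb N$. There is an integer $m>0$, depending only on $n$, with the following property. If $(X,B)$ is a projective klt pair of dimension $n$ with arbitrary real coefficients, and $N\equiv K_X+B$ is a big Cartier divisor, then $|mN|$ defines a birational map.
\end{thm}

The same holds in every Kodaira dimension under the bigness assumption of \cite[1.4]{HX15}.

\begin{thm}\label{t-iitaka}
Fix $n\in\mathbb N$. There is an integer $m>0$, depending only on $n$, with the following property. Let $(X,B)$ be a projective klt pair of dimension $n$ and let $N$ be a Cartier divisor. Assume that either
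\begin{enumerate}
\item $B$ is a big $\R$-divisor and $N\equiv K_X+B$ is pseudo-effective, or
\item $B$ is a $\Q$-divisor, $N\sim_\Q K_X+B$, $\kappa(N)\geq 0$, and $B$ is big on the generic fiber of the Iitaka fibration (see Notation \ref{n}).
\end{enumerate}
Then $|mN|$ is non-empty and defines the Iitaka fibration of $N$.
\end{thm}

Neither the Cartier nor the bigness hypothesis can be dropped. On a weighted projective plane with large weights, the Weil divisor $\mathcal O(1)$ is $\Q$-linearly equivalent to $K_X+B$ for a klt boundary $B$, but its small multiples have no sections. Next, let $\mu_r$ act on $E\times\PP^1$ by translations on the elliptic curve $E$ and by rotations on $\PP^1$. On the quotient $X$, the reduced fiber $N$ over $0$ is Cartier, and $N\sim_\Q K_X+B$ for a general $B\sim_\Q 3N$. We have $\kappa(N)=1$, but $h^0(mN)=1$ for $0<m<r$.

What we actually use is a weaker condition, which we call $\lambda$-integrality (Definition \ref{d-int}). Its main requirement is that rounding up the order of $N$ along any divisor over $X$ costs at most $\lambda$ times the log discrepancy. Unlike the Cartier property, this survives the minimal model program, and we show that it descends to the base of a fibration. The resulting Theorem \ref{t-general} also contains \cite[1.4]{HX15} for finite sets of coefficients.

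The proof in the big case is by induction on the dimension. If Birkar's theorem does not apply, then the inductive hypothesis forces $X$ to be birational to a Fano variety in a bounded family, on which $N$ has very small degree. The main step is to show that the limits of the coefficients of $N$ on these models are rational. If they are not, we approximate an lc place of a bounded complement from two sides, and one of the two approximations violates $\lambda$-integrality. Rational limits are then excluded by a second Mori fiber space.

Several ideas come from earlier work. Birkar \cite{Bir23b} combined bounded complements with toroidalization to study Fano fibrations, and lc places of complements were put in bounded families in \cite{BLX22}. Diophantine approximation was applied to toric discrepancies in \cite{Bor97,AB14}, and valuations are rounded by a different method in \cite{OAI26b}. The toric case of our problem concerns the Chv\'atal--Gomory closure of a convex body, where Kronecker's theorem plays a similar role \cite{DDV14}. We do not use abundance or any of the papers of 2026 cited here. Our constants are not explicit, and we do not treat log canonical pairs.

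The first consequence is a version of Fujita's spectrum conjecture for divisors which need not be nef (for the ample case see \cite{DiC17}).

\begin{cor}\label{c-spec}
Fix $n\in\mathbb N$ and $\delta>0$. Consider the klt pairs $(X,B)$ such that $X$ is smooth and projective of dimension $n$, and $B$ is big and numerically equivalent to a Cartier divisor. Then
$$\tau(X,B)=\inf\{t\geq 0\mid K_X+tB\text{ is pseudo-effective}\}$$
takes only finitely many values in $[\delta,1)$. In particular, these values do not accumulate at $1$.
\end{cor}

The second is a case, in every dimension, of the gap at $1$ predicted by Shokurov's ACC conjecture for minimal log discrepancies. For threefolds the gap is proved in general in \cite{Jia21}.

\begin{cor}\label{c-cone}
Fix $n\geq 2$. There is $\delta>0$ with the following property. Let $L$ be an ample $\Q$-divisor on a normal projective variety $S$, and assume that the cone $X=\Spec\bigoplus_{k\geq0}H^0(S,\lfloor kL\rfloor)$ is klt of dimension $n$. If the divisor $E$ defined by the grading is the only divisor over the vertex with log discrepancy less than $1$, then its log discrepancy is at most $1-\delta$.
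\end{cor}

\section{Preliminaries}
\begin{notation}\label{n}
We work over $\CC$, with the terminology of \cite{KM98,BCHM10}. Boundaries are effective $\Q$-divisors unless otherwise stated. Results over $\CC$ are also applied to geometric generic fibers, whose ground field is isomorphic to $\CC$.

A \emph{valuation} is $v=c\cdot\ord_E$, where $E$ is a prime divisor over $X$ and $c\geq 0$ is real. It is \emph{integral} if $c\in\Z$. Its log discrepancy is $a(v,X,B)$, and $v(N)$ is its value on a $\Q$-Cartier divisor $N$. We often write $E$ for $\ord_E$. A pair is $\epsilon$-lc if $a(E,X,B)\geq\epsilon$ for all $E$.

For a $\Q$-divisor $D$ we write $|D|=|\lfloor D\rfloor|$. If $|D|$ is birational and $\dim X=d$, then $K_X+(d+1)D$ is pseudo-effective, as one sees on a resolution of the moving part. Following \cite{HX15}, we say that $B$ is \emph{big on the generic fiber} of $X\dashrightarrow Z$ if, on a resolution of this map, the strict transform of $B$ plus the reduced exceptional divisor is big over $Z$.

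For $x\in\R^k$, $|x|$ is the sup norm and $\|x\|$ is the distance to $\Z^k$. The denominator of $x\in\Q$ is $\den(x)$, and $\{x\}$ is the fractional part of a real number $x$.
\end{notation}

\begin{defn}\label{d-int}
Let $(X,B)$ be a klt pair and $N$ a $\Q$-Cartier $\Q$-divisor. The \emph{defect} of $N$ at an integral valuation $v$ is
$$d_v(N)=\lceil v(N)\rceil-v(N).$$
For $\lambda\geq1$, we say that $N$ is \emph{$\lambda$-integral} on $(X,B)$ if
\begin{itemize}
\item[(I1)] $d_v(N)\leq\lambda\, a(v,X,B)$ for every integral valuation $v$, and
\item[(I2)] $\den(\ord_DN)\cdot a(D,X,B)\leq\lambda$ for every prime divisor $D$ on $X$.
\end{itemize}
\end{defn}

Since $x\mapsto\lceil x\rceil-x$ is subadditive, it suffices to check (I1) on prime divisors over $X$. For the same reason, if $N$ is $\lambda$-integral and $k\in\mathbb N$, then $kN+\ddiv(h)$ is $k\lambda$-integral for every rational function $h$. Condition (I2) holds for all Weil divisors. The following divisors are $\lambda$-integral:
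\begin{itemize}
\item a Cartier divisor, with $\lambda=1$;
\item $p(K_X+B)$ when $pB$ is a Weil divisor, with $\lambda=p$;
\item a $\Q$-Cartier Weil divisor on an $\epsilon$-lc pair, with $\lambda=1/\epsilon$.
\end{itemize}

\begin{lem}\label{l-basic}
Let $N$ be $\lambda$-integral on a projective klt pair $(X,B)$.
\begin{enumerate}
\item The coefficients of $N$ lie in $\Z+\{-j/k\mid j\in\Z,\ 0\leq j\leq\lambda^2,\ k\in\mathbb N\}$. This is a closed subset of $\R$ contained in $\Q$, and its positive elements are at least $1/(\lambda^2+1)$.
\item If $H$ is a nef and big $\Q$-divisor, then there is $0\leq H'\sim_\Q H$ such that $a(\cdot,X,B+H')\geq\frac12a(\cdot,X,B)$. Hence $N$ is $2\lambda$-integral on $(X,B+H')$.
\item Suppose that $N$ is a Weil divisor and $N\equiv p(K_X+B)$ with $0<p\leq\lambda$. If $(X',B')$ is a minimal model of $(X,B)$, then the pushforward $N'$ is $\lambda$-integral on $(X',B')$.
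\end{enumerate}
\end{lem}
\begin{proof}
For (1), multiply (I1) by $\den(\ord_DN)$ and use (I2). For (2), choose $H'$ so that $(X,B+2H')$ is klt. For (3), let $E\geq0$ be the difference of the pullbacks of $K_X+B$ and $K_{X'}+B'$ to a common resolution. Then $v(N')=v(N)-p\,v(E)$ and $a(v,X',B')=a(v,X,B)+v(E)$. Thus $d_v(N')\leq d_v(N)+p\,v(E)\leq\lambda\,a(v,X',B')$.
\end{proof}

\begin{defn}\label{d-disc}
Let $(X,B)$ be a projective klt pair and $f\colon X\to Z$ a contraction with $K_X+B\sim_\Q f^*L$. For a prime divisor $D$ over $Z$ we put
$$a_Z(D)=\min\{a(w,X,B)\mid w|_{\CC(Z)}=\ord_D\},$$
and we extend $a_Z$ to all valuations by homogeneity. This is the log discrepancy of the discriminant b-divisor. Equivalently, it is the log canonical threshold of the pullback of $D$ over the generic point of $D$.
\end{defn}

\begin{lem}\label{l-cbf}
In the setting of Definition \ref{d-disc}, there is a klt pair $(Z,B_Z)$ such that $K_Z+B_Z\sim_\Q L$ and $\frac12a_Z\leq a(\cdot,Z,B_Z)\leq a_Z$.
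\end{lem}
\begin{proof}
Let $Z'\to Z$ be a sufficiently high resolution, with discriminant $B_{Z'}$ and moduli part $M$. By \cite[3.3]{Amb05}, $M$ is nef and abundant. So there is $0\leq M'\sim_\Q M$ such that $(Z',B_{Z'}+2M')$ is sub-klt. As in \cite[4.1]{Amb05}, let $B_Z$ be the pushforward of $B_{Z'}+M'$.
\end{proof}

\subsection{Boundedness}
We use the following known results.

\begin{thm}[{\cite[1.1, 1.8]{Bir21}, \cite{HJ25}}]\label{t-bab}
Fix $n$ and $\epsilon>0$. The $\epsilon$-lc Fano varieties $F$ of dimension at most $n$ form a bounded family. Moreover there are $q\in\mathbb N$ and $c_0>0$ such that, for all such $F$,
\begin{enumerate}
\item $-qK_F$ is very ample, and $qD$ is Cartier for every $\Q$-Cartier Weil divisor $D$;
\item if $(F,\Theta)$ is $\frac\epsilon2$-lc, with $\Theta=0$ or $\Theta\equiv-K_F$, then $(F,\Theta+c_0G)$ is lc for every $0\leq G\equiv-K_F$.
\end{enumerate}
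\end{thm}
Degrees on $F$ are always measured with respect to $-qK_F$.

\begin{thm}[{\cite[1.1]{Bir23a}}]\label{t-pol}
Fix $n$ and $\epsilon>0$. There is $m$ with the following property. Let $Y$ be a projective $\epsilon$-lc variety of dimension $n$, and let $M$ be a nef and big $\Q$-divisor such that $M-K_Y$ is pseudo-effective. Suppose that $M=M_1+M_2$, where $M_1$ is a pseudo-effective Weil divisor and all non-zero coefficients of $M_2$ are at least $1$. Then $|mM|$ is birational.
\end{thm}

\begin{lem}\label{l-comp}
Fix $n$. There is $l\in\mathbb N$ with the following property. Let $X$ be of Fano type over $Z$ with $\dim X\leq n$, let $(X,\Gamma)$ be lc with $K_X+\Gamma\sim_{\Q,Z}0$, and let $u$ be a valuation with $a(u,X,\Gamma)=0$. Then, over a neighborhood of any point of $Z$, there is an lc pair $(X,\Lambda)$ such that $l(K_X+\Lambda)\sim0$ and $a(u,X,\Lambda)=0$.
\end{lem}
\begin{proof}
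This is a standard form of the boundedness of complements (cf.\ \cite{BLX22}). Perturbing $\Gamma$ towards a log Fano boundary, we find a $\Q$-factorial model of Fano type over $Z$ on which $u$ is given by a prime divisor $S$. Run a $-(K+S)$-MMP over $Z$, apply \cite[1.7, 1.8]{Bir19} to its output, and take the crepant transform on $X$.
\end{proof}

\begin{lem}\label{l-mfs}
Let $(Y,\Theta)$ be a projective $\Q$-factorial klt pair such that $\Theta$ is big and $K_Y+\Theta$ is pseudo-effective but not big. Then there are a $(K_Y+\Theta)$-non-positive birational contraction $Y\dashrightarrow W$ and a $K_W$-Mori fiber space $W\to Z$ such that $K_W+\Theta_W\equiv_Z0$.
\end{lem}
\begin{proof}
By \cite{BCHM10} we may take a good minimal model, and then run a $K$-MMP over the base of its Iitaka fibration.
\end{proof}

\subsection{Approximation of log canonical places}
The next proposition says that an lc place of a bounded complement can be rounded as if it were a point of a torus of bounded dimension. Only the generic fiber is assumed to be bounded.

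\begin{prop}\label{p-approx}
Fix $n,l\in\mathbb N$ and $\epsilon>0$. There are $k\in\mathbb N$ and $C>2$ with the following property. Let $X\to Z$ be a contraction with $\dim Z<\dim X\leq n$, and put $K=\CC(Z)$. Assume that the generic fiber has a birational contraction to a variety $F$ over $K$ which is geometrically an $\epsilon$-lc Fano variety. Let $(X,\Lambda)$ be lc with $l(K_X+\Lambda)\sim0$, and let $u\neq0$ be a valuation with $a(u,X,\Lambda)=0$. Assume that either
\begin{itemize}
\item[(a)] $Z$ is a point, or
\item[(b)] $Z$ is smooth and $u|_K=\ord_D$ for a prime divisor $D\subset Z$.
\end{itemize}
Then there is $z\in\R^k$ such that, whenever $m\in\mathbb N$ and $\|mz\|\leq\rho\leq1/C$, there is an integral valuation $w$ with $a(w,X,\Lambda)=0$, $w|_K=m\,u|_K$, and
$$|w(h)-m\,u(h)|\leq C\rho\deg h\qquad\text{for all }h\in\CC(X)^*.$$
Here $\deg h$ is the degree of the divisor of zeros of $h$ on $F$.
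\end{prop}
\begin{proof}
\emph{Step 1. A toroidal model.} Put $d=\dim F$. By Theorem \ref{t-bab}, the embedded pair $(F,\Supp\Lambda_F)$ is the pullback of a fixed projective family $(\sF,\mathcal L)\to T$ of finite type over $\CC$ by a morphism $\Spec K\to T$.

We apply toroidalization (\cite[2.1]{AK00}, \cite[1.1]{ADK13}) and Noetherian induction on $T$. Replacing $T$ by one of finitely many strata, we obtain a toroidal morphism $\sF'\to T'$ of smooth projective varieties with snc boundaries, with the following properties. The variety $T$ is an open subset of the complement of the boundary of $T'$. Over $T$ there is a fiberwise birational morphism $\sF'\to\sF$. It identifies the complement of the boundary with an open subset of $\sF\setminus\mathcal L$.

Cover $\sF'$ by finitely many open sets, on each of which the boundary components are principal and $\Omega^1_{\sF'/T'}(\log)$ has a basis $d\log g_1,\dots,d\log g_d$. We may assume that each $g_i$ is a unit times a monomial in the equations of the boundary components. All constants below depend only on these finitely many data.

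In case (a), let $(X^\sharp,\Sigma)$ be the fiber of $\sF'$ with its boundary. In case (b), shrink $Z$ around the generic point of $D$ so that $D$ is smooth and $\Spec K\to T$ extends to a morphism $Z\to T'$ which maps $Z\setminus D$ into $T$. Let $X^\sharp$ be the fiber product of $\sF'$ and $(Z,D)$ over $T'$ in the category of fine saturated log schemes. It is log smooth over $(Z,D)$, so it is a toroidal variety \cite{Kat94}. We call its boundary $\Sigma$.

In both cases $X^\sharp$ is proper over $Z$ and birational to $X$. After shrinking $Z$, the crepant transform $\Lambda^\sharp$ of $\Lambda$ is supported on $\Sigma$. As $(X,\Lambda)$ is lc, $\Sigma-\Lambda^\sharp$ is effective. It is $\Q$-Cartier, and
$$a(v,X,\Lambda)=a(v,X^\sharp,\Sigma)+v(\Sigma-\Lambda^\sharp).$$
Both terms on the right vanish at $u$. So $u$ is a toroidal valuation. Let $\sigma$ be the cone containing $u$ in its relative interior. The second term is linear and non-negative on $\sigma$, so $a(\cdot,X,\Lambda)$ vanishes on $\sigma$.

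\emph{Step 2. Rounding.} Choose one of our open sets containing the center of $u$ on $\sF'$. Let $y_1,\dots,y_k$ be the equations of the boundary components through this center. The number $k$ is bounded, and we may add zero coordinates to make it constant in the statement. Put $z=(u(y_j))_j$.

In case (a) we have $\sigma=\R^k_{\geq0}$, with coordinates $x_j=v(y_j)$. In case (b), the construction of the fiber product gives
$$\sigma=\{(x,m)\in\R^k_{\geq0}\times\R_{\geq0}\mid\varphi(x)=mb\}.$$
Here $m$ is the value on a local equation of $D$. The integer matrix $\varphi$ describes $\sF'\to T'$ and belongs to a finite set. The integer vector $b$ records the orders along $D$ of the boundary components of $T'$; we have no bound for it. In both cases the integer points of $\sigma$ are integral valuations.

Now fix $m$ with $\|mz\|\leq\rho$. Let $\sigma_m$ be $\sigma$ in case (a), and the slice of $\sigma$ at height $m$ in case (b). Let $x\in\Z^k$ be the integer point nearest to $mz$. Then $x\geq0$. In case (b), the integer vector $\varphi(x)-mb=\varphi(x-mz)$ has norm less than $1$ if $C$ is large, so it is zero. Thus $x\in\sigma_m$, and we let $w$ be the corresponding valuation.

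\emph{Step 3. The estimate.} The rational map $X^\sharp\dashrightarrow(\PP^1)^d\times Z$ given by $g=(g_1,\dots,g_d)$ is generically finite. Equip the target with the toric boundary, plus $D$ in case (b). Its logarithmic volume form pulls back to a generator of $K_{X^\sharp}+\Sigma$ at the center of $u$. Hence every rational point $v\in\sigma_m$ restricts to an lc place of the target, that is, to a monomial valuation:
$$v\Big(\sum_I c_Ig^I\Big)=\min_I\big(m\,u(c_I)+\langle I,v(g)\rangle\big)\qquad(c_I\in K).$$
The vector $v(g)$ is a linear function of $x$ with bounded coefficients.

If $h\in K$ there is nothing to prove. Otherwise let $\sum_j\Phi_j(g)h^j=0$ be the equation of the image of $(g,h)\colon F\dashrightarrow(\PP^1_K)^{d+1}$. Its degree in $g_i$ is at most the intersection number, on a resolution, of the moving parts of the pencils defined by $h$ and by the $g_{i'}$ with $i'\neq i$. Since the $g_{i'}$ have bounded degree, this is at most a constant times $\deg h$.

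Two terms of the equation have the same value at $v$. So
$$v(h)=\frac{v(\Phi_j)-v(\Phi_{j'})}{j'-j}\qquad\text{for some }j\neq j'.$$
Thus the continuous piecewise linear function $v\mapsto v(h)$ agrees, at each point of the convex set $\sigma_m$, with one of finitely many affine functions whose slopes are at most a constant times $\deg h$. It is therefore Lipschitz with constant $C\deg h$. Compare its values at $x$ and at $mz$.
\end{proof}

We will combine this with two elementary lemmas.

\begin{lem}\label{l-kron}
Let $z\in\R^k$ and $0\neq\zeta\in\R^e$. Let $r\in\R^e$ be such that $1,r_1,\dots,r_e$ are linearly independent over $\Q$. For every $\rho\in(0,1)$ there are $m\in\mathbb N$ and $y\in\Z^e$ such that
$$\|mz\|<\rho,\qquad|m\zeta-y|<\rho,\qquad0<\{\langle r,y\rangle\}<\tfrac12.$$
\end{lem}
\begin{proof}
By Dirichlet's theorem there are $m_1>1/|\zeta|$ and $y_1\in\Z^e$ with $\|m_1z\|<\rho/2$ and $|m_1\zeta-y_1|<\rho/2$. Then $y_1\neq0$, so $\langle r,y_1\rangle$ is irrational. Apply the same theorem to $(z,\zeta,\langle r,\zeta\rangle)$. We obtain $m_2>m_1$ and $y_2$ for which $\|m_2z\|$, $|m_2\zeta-y_2|$ and $\|\langle r,y_2\rangle\|$ are as small as we like. One of the two pairs $(m_2\pm m_1,y_2\pm y_1)$ has the required properties.
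\end{proof}

\begin{lem}\label{l-onesided}
Let $\rho\in(0,1)$, $R=\lceil1/\rho\rceil^k$ and $p=(2R)!$. Let $z\in\R^k$, $y\in\R$ and $T>0$. Suppose that $\lceil my\rceil-my<\frac12$ for all positive integers $m\leq T$ with $\|mz\|\leq\rho$. Then $\lceil py\rceil-py\leq2pR^2/T$.
\end{lem}
\begin{proof}
We may assume that $T\geq2R^2$. No positive integer $m_1\leq T/R$ satisfies $0<\{m_1y\}\leq\frac1{2R}$. Indeed, there is $1\leq j\leq R$ with $\|jm_1z\|\leq\rho$, and $m=jm_1$ would contradict the hypothesis.

Choose $1\leq q\leq2R$ with $\|qy\|\leq\frac1{2R}$. By the previous paragraph, $\delta=\lceil qy\rceil-qy$ is at most $\frac1{2R}$. If $\delta>0$, put $i=\lceil1/\delta\rceil-1$. Then $0<\{iqy\}\leq\delta$, so $q/\delta>iq>T/R$. Hence $\delta\leq2R^2/T$ in every case. Since $q$ divides $p$, the lemma follows.
\end{proof}

\section{The main result}
We first treat big divisors.

\begin{thm}\label{t-main}
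Fix $n\in\mathbb N$ and $\lambda\geq1$. There is an integer $m>0$ with the following property. If $(X,B)$ is a projective klt pair of dimension $n$, and $N\equiv K_X+B$ is nef, big and $\lambda$-integral, then $|mN|$ is birational.
\end{thm}
\begin{proof}
We use induction on $n$, for all $\lambda$ at once. We may assume that $X$ is $\Q$-factorial. We write $a(v)=a(v,X,B)$, and we also write $N$ for the pullback of $N$ to a model over $X$. Let $m(N)$ be the least $m$ such that $|mN|$ is birational. Every multiple of $m(N)$ has the same property, so it suffices to bound $m(N)$.

\medskip
\emph{Step 1. Comparison with a threshold.} For $0<\epsilon\leq\frac12$, let $Y_\epsilon\to X$ be a $\Q$-factorial model which extracts exactly the divisors $E$ with $a(E,X,0)<\epsilon$ \cite[1.4.3]{BCHM10}. Then $Y_\epsilon$ is $\epsilon$-lc, and the extracted divisors satisfy $a(E)<\epsilon$. Let $t_\epsilon$ be the least $t\geq0$ such that $K_{Y_\epsilon}+tN$ is pseudo-effective. We claim that
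\begin{equation}\label{e-compare}
\frac{t_\epsilon}{n+1}\leq m(N)\leq C(n,\lambda,\epsilon)\,(t_\epsilon+1).
\end{equation}
The first inequality was noted in Notation \ref{n}. For the second, let $B_Y$ be the crepant boundary on $Y=Y_\epsilon$, and let $S$ be the reduced sum of its components of coefficient at least $\frac12$. All extracted divisors lie in $S$. Let $k$ be the least multiple of $\lfloor2\lambda\rfloor!$ with $k\geq4(t_\epsilon+1)$. By (I2), $kN$ has integer coefficients outside $S$. Hence
$$M_1:=\lfloor kN\rfloor-S\geq kN-2S\geq kN-4B_Y.$$
As $(t_\epsilon+1)N-B_Y\equiv K_Y+t_\epsilon N$ is pseudo-effective, so is $M_1$. The non-zero coefficients of $kN-M_1$ are at least $1$, and $kN-K_Y\equiv(k-1)N+B_Y$ is pseudo-effective. Theorem \ref{t-pol} applied to $kN$ proves \eqref{e-compare}.

\medskip
\emph{Step 2. A Mori fiber space.} Let $m_1$ be an integer for which the theorem holds in all dimensions less than $n$, with $8\lambda$ in place of $\lambda$. Fix
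$$\epsilon=\frac1{8\lambda nm_1}.$$
Suppose that there is a sequence of triples $(X,B,N)$ with $m(N)\to\infty$. We omit the index of the sequence and pass to subsequences freely. Constants and the symbol $o(1)$ refer to this sequence. Put $Y=Y_\epsilon$ and $t=t_\epsilon$. Then $t\to\infty$ by \eqref{e-compare}.

Choose $0\leq\Theta\sim_\R tN$ on $Y$ such that $(Y,2\Theta)$ is klt. Then $(Y,\Theta)$ is $\frac\epsilon2$-lc. Lemma \ref{l-mfs}, which also holds for real boundaries, gives $Y\dashrightarrow W\to Z$. Let $N_W$ and $\Delta$ be the pushforwards of $N$ and $B_Y$. Then
$$N_W\equiv_Z-\tfrac1tK_W,\qquad\Delta\equiv_Z-\big(1+\tfrac1t\big)K_W.$$
In particular $t$ is rational. Put
$$A(v)=a(v,W,0),\qquad\sigma(v)=v(N_W)-v(N).$$
Since $N$ is nef, $\sigma\geq0$ by the negativity lemma. The same lemma applied to $K_X+B-N\equiv0$, and the non-positivity of $Y\dashrightarrow W$, give
\begin{equation}\label{e-basic}
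a(v)=a(v,W,\Delta)+\sigma(v),\qquad A(v)-t\sigma(v)\geq a(v,Y,0).
\end{equation}
Thus $W$ is $\epsilon$-lc and $\sigma\leq A/t$. For $0\leq\tau\leq1$ it follows that
\begin{equation}\label{e-tau}
(1-\tau)a(v)+\big(\tau-\tfrac1t\big)A(v)\leq a\big(v,W,(1-\tau)\Delta\big)\leq a(v)+\tau A(v).
\end{equation}

\medskip
\emph{Step 3. The base $Z$ is a point.} Suppose not. Let $F$ be the geometric generic fiber of $W\to Z$, so $0<\dim F<n$. Each prime divisor over $F$ determines a prime divisor over $X$, so $a(E)$ and $\ord_EN$ are defined for divisors $E$ over $F$. Thus $N$ induces a nef and big b-divisor on $F$.

Put $\Delta'=(1-\frac1t)\Delta|_F$. Then $-(K_F+\Delta')$ is ample, and $a(\cdot,F,\Delta')\geq a/2$ by \eqref{e-tau}. So there is $\Gamma\geq\Delta'$ such that $K_F+\Gamma\sim_\Q0$ and
$$a(\cdot,F,\Gamma)\geq\tfrac12a(\cdot,F,\Delta')\geq\tfrac14a.$$
Let $F'\to F$ be a $\Q$-factorial model which extracts exactly the exceptional divisors with $a(E,F,\Delta')<1$. It is of Fano type, and the crepant pullback of $\Gamma$ is effective. Define a divisor $N^+$ on $F'$ by
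$$\ord_EN^+=\begin{cases}\ord_EN&\text{if $E$ is a divisor on $F$ and $a(E)\geq\epsilon$,}\\ \lceil\ord_EN\rceil&\text{otherwise.}\end{cases}$$
It is big. Run an $N^+$-MMP $F'\dashrightarrow F''$, and let $N''$ be the resulting nef and big divisor. Let $(F'',\Gamma'')$ be the crepant transform of $(F,\Gamma)$.

We claim that $N''$ is $4\lambda$-integral on $(F'',\Gamma'')$. Let $E$ be a prime divisor on $F'$. Since $N$ is nef and its trace on $F'$ is at most $N^+$, the negativity lemma gives
$$\ord_EN\leq\ord_EN''\leq\ord_EN^+\leq\lceil\ord_EN\rceil.$$
So $d_E(N'')\leq d_E(N)\leq4\lambda\,a(E,F,\Gamma)$. If $E$ is exceptional over $F'$, then $a(E,F,\Gamma)\geq\frac12$ and (I1) is trivial. Finally, a component $D$ of $N''$ with non-integer coefficient is a divisor on $F$ with $a(D)\geq\epsilon$. It therefore comes from a divisor on $X$, and its coefficient is $\ord_DN$. By \eqref{e-tau} we have $a(D,F,\Gamma)\leq a(D)+\frac1t\leq2a(D)$ for large $t$. This gives (I2).

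By Lemma \ref{l-basic}(2) with $H=N''$, and by induction, $|m_1N''|$ is birational. Hence $K_F+nm_1N^+_F$ is pseudo-effective, where $N_F^+$ is the pushforward of $N^+$. A prime divisor on $F$ with $a(D)<\epsilon$ has defect less than $\lambda\epsilon$, and its coefficient in $\Delta|_F$ exceeds $\frac12$. Therefore $N^+_F\leq(N_W+2\lambda\epsilon\Delta)|_F$. Taking degrees, we get
$$1\leq nm_1\Big(\frac1t+2\lambda\epsilon\Big(1+\frac1t\Big)\Big)=\frac14+o(1),$$
a contradiction.

\medskip
\emph{Step 4. The bounded model.} Now $W$ is a $\Q$-factorial $\epsilon$-lc Fano variety of Picard number one. By Theorem \ref{t-bab}(2) with $\Theta=0$, there is a constant $C$ such that
\begin{equation}\label{e-izumi}
v(G)\leq C\,A(v)\deg G\qquad\text{for every effective $G$ on $W$ and every $v$.}
\end{equation}
The same theorem shows that $(W,(1+c_0)\Theta_W)$ is lc. Since $v(\Theta_W)=v(\Theta)+t\sigma(v)$, there is a constant $c>0$ with $A-t\sigma\geq cA$.

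As $K_W+tN_W\equiv0$, the divisor $K_X+tN$ is numerically equivalent to the divisor $R$ on $X$ determined by
$$v(R)=A(v)-t\sigma(v)-a(v,X,0)\qquad\text{for all }v.$$
By \eqref{e-basic}, $R$ is effective. Moreover
\begin{equation}\label{e-R}
\begin{aligned}
\ord_DR&\geq\tfrac c2A(D)&&\text{if $D$ is a prime divisor on $X$ with $A(D)\geq2/c$,}\\
\ord_SR&\leq1&&\text{if $S$ is a prime divisor on $W$.}
\end{aligned}
\end{equation}

Let $S_j$ be the components of $\Delta$ of coefficient at least $\frac12$. Their number and degrees are bounded, so we may assume that they are constant. As in Step 1, we can write $N_W=N^0+\sum y_jS_j$, where $\lfloor2\lambda\rfloor!\,N^0$ is a Weil divisor and $y_j\in[0,1)$. We may assume that $y_j\to\bar y_j$. Since $\deg N_W\to0$, the degree of $N^0$ is eventually constant, and $N^0+\sum\bar y_jS_j$ has degree zero.

Expand the $\bar y_j$ in a basis $1,r_1,\dots,r_e$ of the $\Q$-vector space spanned by them and by $1$. We get
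$$N^0+\sum_j\bar y_jS_j=G_0+\sum_{\alpha=1}^er_\alpha G_\alpha,$$
where the $G_\alpha$ are $\Q$-divisors of degree zero with bounded denominators. For $\alpha\geq1$, $G_\alpha$ is a fixed non-zero combination of the $S_j$. By Theorem \ref{t-bab}(1), a fixed multiple $pG_\alpha$ is Cartier and numerically trivial. So $pG_\alpha=\ddiv(g_\alpha)$ for a rational function $g_\alpha$. Using \eqref{e-izumi} and $\sigma\leq A/t$, we obtain
\begin{equation}\label{e-expand}
v(pN)=v(g_0)+\sum_{\alpha=1}^er_\alpha v(g_\alpha)+o(1)A(v),
\end{equation}
uniformly in $v$. For $\alpha\geq1$, the degree of $g_\alpha$ and the ratio $|v(g_\alpha)|/A(v)$ are bounded.

\medskip
\emph{Step 5. We have $e=0$.} Suppose that $e\geq1$, and put $g=g_1$. We will find an integral valuation with small log discrepancy and large defect.

First consider a sequence of prime divisors $D$ on $X$ with $A(D)$ bounded. On a subsequence, the integers $\ord_Dg_\alpha$ with $\alpha\geq1$ are constant. By \eqref{e-expand}, $\ord_D(pN)$ converges modulo $\Z$ to $\sum r_\alpha\ord_Dg_\alpha$. This limit is rational by Lemma \ref{l-basic}(1), so $\ord_Dg=0$. It follows that the minimum of $A(D)$ over the components $D$ of $\ddiv_X(g)$ tends to infinity.

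Let $\theta$ be the maximum of $|\ord_Dg|/A(D)$ over these components. By \eqref{e-R}, we have $\pm\ddiv_X(g)\leq\frac{2\theta}cR$. Evaluating at a divisor $S_j$ with $\ord_{S_j}g\neq0$ gives $1\leq2\theta/c$. So, after possibly replacing $g$ by $g^{-1}$, there are prime divisors $D$ on $X$ with
$$\ord_Dg\geq\tfrac c2A(D),\qquad A(D)\to\infty,\qquad a(D)\leq1.$$

Put $\tau=\max\{2/t,1/A(D)\}$ and $\Delta'=(1-\tau)\Delta$. Then $\tau\to0$ and $-(K_W+\Delta')$ is ample. By \eqref{e-tau}, $(W,\Delta')$ is klt and $a(D,W,\Delta')\leq2\tau A(D)$. Let $s$ be the largest number such that $(W,\Delta'+s\ddiv(g))$ is sub-lc. Testing at $D$ gives $0<s\leq4\tau/c$. Since $\ddiv_W(g)$ is a fixed combination of the $S_j$, the divisor $\Delta'+s\ddiv(g)$ is eventually effective.

Let $u$ be an lc place of this pair, normalized so that $A(u)=1$. By \eqref{e-tau},
$$s\,u(g)=a(u,W,\Delta')\geq(1-\tau)a(u)+\tfrac\tau2.$$
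Hence $u(g)\geq c/8$ and $a(u)\to0$. The anti-log-canonical divisor of our lc pair is ample, so by Lemma \ref{l-comp} there is an lc pair $(W,\Lambda)$ with $l(K_W+\Lambda)\sim0$ and $a(u,W,\Lambda)=0$. Let $z\in\R^k$ be given by Proposition \ref{p-approx}(a). We may assume that $z$ converges modulo $\Z^k$, and that the vector $(u(g_\alpha))_{\alpha\geq1}$ converges. The limit $\zeta$ of the latter is non-zero.

Fix a small $\rho>0$, and apply Lemma \ref{l-kron} to these limits. This gives $m$ and $y$ which do not depend on the index of the sequence. Far along the sequence, Proposition \ref{p-approx} gives an integral valuation $w$ with $a(w,W,\Lambda)=0$. Its estimate extends to all effective $\Q$-divisors $G$ on $W$:
$$|w(G)-m\,u(G)|\leq C\rho\deg G.$$
Indeed, $G$ is $\Q$-linearly equivalent to a multiple of a hyperplane section which contains neither the center of $u$ nor that of $w$.

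We apply this three times. First, if $\rho$ is small, the integer $w(g_\alpha)$ equals $y_\alpha$ for $\alpha\geq1$. Second, $A(w)=w(\Lambda)$ is bounded along the sequence, because $u(\Lambda)=A(u)=1$. Third, by \eqref{e-basic},
$$a(w)=w(\Lambda-\Delta)+\sigma(w)\leq m\,a(u)+C'\rho+A(w)/t=C'\rho+o(1),$$
where $C'$ is independent of $\rho$. On the other hand, \eqref{e-expand} shows that
$$d_w(pN)\longrightarrow1-\{\langle r,y\rangle\}>\tfrac12.$$
If $p\lambda C'\rho<\frac12$, this contradicts the inequality $d_w(pN)\leq p\lambda\,a(w)$.

\medskip
\emph{Step 6. Conclusion.} Put $G=pN-\ddiv(g_0)$ on $X$. It is $p\lambda$-integral, and $|v(G)|\leq o(1)A(v)$ by \eqref{e-expand} and Step 5. By Lemma \ref{l-basic}(1), the positive coefficients of $G$ are at least $\delta=1/(p^2\lambda^2+1)$. Hence $A(D)\to\infty$ uniformly over the corresponding components $D$. By \eqref{e-R},
$$G\leq\eta R,\qquad\text{where }\eta\to0.$$

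Put $\epsilon'=1/(2p\lambda)$, and consider $\pi\colon Y'=Y_{\epsilon'}\to X$ and $t'=t_{\epsilon'}$. By \eqref{e-compare}, $t'\to\infty$ and $t/t'$ is bounded. Along an exceptional divisor of $\pi$ the defect of $G$ is less than $\frac12$. So all positive coefficients of $\pi^*G$ are also at least $\delta$.

As in Step 2, there is a birational contraction from $Y'$ to a Mori fiber space with $\epsilon'$-lc general fibers, on which $K+t'N$ is relatively numerically trivial. These fibers are bounded. A general complete intersection curve in a general fiber lifts to a curve $\gamma$ in the smooth locus of $Y'$. It moves in a covering family, and $t'N\cdot\gamma=-K_{Y'}\cdot\gamma$ is positive and bounded.

Since $\pi^*G\cdot\gamma=pN\cdot\gamma>0$, the curve $\gamma$ meets the positive part $(\pi^*G)_+$ of $\pi^*G$. Its intersection numbers with prime divisors are non-negative integers. As $R\equiv(t+1)N-B$, we get
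$$\delta\leq(\pi^*G)_+\cdot\gamma\leq\eta\,\pi^*R\cdot\gamma\leq\eta\,(t+1)N\cdot\gamma=\eta\,\frac{t+1}{t'}\,(-K_{Y'}\cdot\gamma)\longrightarrow0.$$
This contradiction proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-big}]
The condition $K_X+B\equiv N$ defines a rational affine space of divisors with given support. So we may perturb $B$ and assume that it is a $\Q$-divisor. By \cite{BCHM10}, $(X,B)$ has a minimal model $(X',B')$. By Lemma \ref{l-basic}(3), the pushforward $N'$ is $1$-integral. It is nef and big, and $H^0(X,mN)=H^0(X',mN')$ for all $m\geq0$. We conclude by Theorem \ref{t-main}.
\end{proof}

Next we show that $\lambda$-integrality descends along fibrations. This takes the place of the bound on the denominators of the moduli part used in \cite{HX15}.

\begin{prop}\label{p-descent}
Fix $n\in\mathbb N$ and $\lambda\geq1$. There are $p\in\mathbb N$ and $\lambda'\geq1$ with the following property. Let $(X,B)$ be a projective klt pair of dimension at most $n$, and let $f\colon X\to Z$ be a contraction with rationally connected general fiber such that $K_X+B\sim_{\Q,Z}0$. Let $N_Z$ be a $\Q$-Cartier $\Q$-divisor such that $f^*N_Z$ satisfies \textup{(I1)} with constant $\lambda$. Then
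$$d_D(pN_Z)\leq\lambda'a_Z(D)\qquad\text{for every prime divisor $D$ over $Z$.}$$
\end{prop}
\begin{proof}
First assume that $X$ is terminal and $f$ is a Mori fiber space, with generic fiber $F$. Put $t=a_Z(D)$ and $y=\ord_DN_Z$. Choose a smooth model $Z'$ of $Z$ containing $D$, and a log resolution $X'\to X$ with a morphism $f'\colon X'\to Z'$. We shrink $Z'$ freely around the generic point of $D$. Let $B'$ be the crepant sub-boundary on $X'$. We may assume that $B'$, $f'^*D$ and the exceptional divisors together have snc support. Then $(X',B'+tf'^*D)$ is sub-lc, and some component $S$ of $f'^*D$ has coefficient one.

Define $\Gamma'\geq B'+tf'^*D$ as follows. Raise the coefficients of all components of $f'^*D$ to $1$, and raise those of the horizontal exceptional divisors to a number sufficiently close to $1$. Then $\Gamma'$ is effective and big over $Z'$, and $(X',\Gamma'-\tau f'^*D)$ is klt for small $\tau>0$. Over $Z'$, the divisor $K_{X'}+\Gamma'$ is $\Q$-linearly equivalent to $E=\Gamma'-B'-tf'^*D\geq0$. The horizontal part of $E$ is exceptional over $F$, and $S\not\subset\Supp E$.

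Run a $(K_{X'}+\Gamma')$-MMP with scaling over $Z'$ \cite{BCHM10}. It contracts only components of $E$. By the negativity lemma and Zariski's lemma it contracts all of them. The result $(X'',\Gamma)$ is an lc pair, crepant to $(X',B'+tf'^*D)$. The variety $X''$ is of Fano type over $Z'$, and its generic fiber is isomorphic to $F$ in codimension one.

Let $u$ be the multiple of $\ord_S$ which restricts to $\ord_D$. By Lemma \ref{l-comp}, $u$ is an lc place of an lc pair $(X'',\Lambda)$ with $l(K_{X''}+\Lambda)\sim0$. Let $z$ be given by Proposition \ref{p-approx}(b). The divisor $\Lambda-\Gamma$ is $\Q$-principal, its positive part has bounded degree on $F$, and $u(\Lambda-\Gamma)=0$. So, whenever $\|mz\|\leq\rho\leq1/C$, there is an integral valuation $w$ which restricts to $m\ord_D$ and satisfies
$$a(w,X,B)=mt+a(w,X'',\Gamma)=mt+w(\Lambda-\Gamma)\leq mt+C'\rho.$$
Here $C'$ depends only on $n$. Since $w(f^*N_Z)=my$, condition (I1) gives
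$$\lceil my\rceil-my\leq\lambda(mt+C'\rho).$$
Fix $\rho\leq1/C$ with $\lambda C'\rho\leq\frac14$. Lemma \ref{l-onesided} with $T=1/(5\lambda t)$ now gives $d_D(pN_Z)\leq10\lambda pR^2t$, as required.

In general we use induction on the relative dimension, the birational case being trivial. Replace $(X,B)$ by a $\Q$-factorial terminal model and run a $K_X$-MMP over $Z$. This changes neither the log discrepancies of the pair nor the values of $f^*N_Z$. As the general fiber is uniruled, we reach a Mori fiber space $X\to Z_1$ over $Z$. Let $(Z_1,B_1)$ be given by Lemma \ref{l-cbf}. By the first case, the pullback to $Z_1$ of a fixed multiple of $N_Z$ satisfies (I1) on $(Z_1,B_1)$ with a bounded constant. The general fiber of $Z_1\to Z$ is rationally connected. Since $a(\cdot,Z_1,B_1)\leq a_{Z_1}$, the function $a_Z$ defined by $(Z_1,B_1)$ is at most the one defined by $(X,B)$. The inductive hypothesis for $Z_1\to Z$ finishes the proof.
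\end{proof}

The case of Kodaira dimension zero follows by turning a torsion class into a multiple fiber.

\begin{prop}\label{p-torsion}
Fix $n\in\mathbb N$ and $\lambda\geq1$. There is an integer $m>0$ with the following property. Let $(X,B)$ be a projective klt pair of dimension at most $n$ such that $B$ is big and $K_X+B\sim_\Q0$. If $N\sim_\Q0$ is a $\lambda$-integral Weil divisor, then $mN\sim0$.
\end{prop}
\begin{proof}
Let $r$ be the order of $N$. Let $\tilde X\to X$ be the associated cyclic cover, which is \'etale in codimension one. The pullback of $N$ is $\ddiv(\psi)$, where $\mu_r$ acts on $\psi$ by a faithful character. The variety $\tilde X$ is of Fano type, hence rationally connected \cite{Zha06}.

Let $\mu_r$ act on the coordinate $x$ of $\PP^1$ by the same character, and consider
$$f\colon V=(\tilde X\times\PP^1)/\mu_r\longrightarrow Z=\PP^1/\mu_r.$$
Let $(V,B_V)$ be the crepant quotient of the product of $(\tilde X,\tilde B)$ with $\PP^1$. It is klt, and $K_V+B_V\sim_{\Q,Z}0$. For the projection $V\to X$ we have $a(w,V,B_V)\geq a(w|_{\CC(X)},X,B)$ for all $w$. So the pullback $N_V$ of $N$ satisfies (I1) with constant $\lambda$.

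Put $N_Z=\frac1r([0]-[\infty])$. The function $\psi/x$ is invariant, and $N_V=f^*N_Z+\ddiv(\psi/x)$. Hence Proposition \ref{p-descent} applies to $N_Z$. The fiber over $0$ has multiplicity $r$, so $a_Z([0])\leq1/r$. If $r>p$, we obtain $1-p/r\leq\lambda'/r$. Thus $r\leq p+\lambda'$.
\end{proof}

\begin{thm}\label{t-general}
Fix $n\in\mathbb N$ and $\lambda\geq1$. There is an integer $m>0$ such that if
\begin{enumerate}
\item $(X,B)$ is a projective klt pair of dimension $n$,
\item $N\sim_\Q b(K_X+B)$ is a $\lambda$-integral Weil divisor, where $1\leq b\leq\lambda$ is an integer, and
\item $\kappa(N)\geq0$ and $B$ is big on the generic fiber of the Iitaka fibration,
\end{enumerate}
then $|mN|$ is non-empty and defines the Iitaka fibration.
\end{thm}
\begin{proof}
As in \cite{HX15}, the pair has a good minimal model by \cite{BCHM10} and \cite[4.4]{Lai11} (see also \cite[2.12]{HX13}). By Lemma \ref{l-basic}(3) we may assume that $N$ is semiample. Let $f\colon X\to Z$ be its Iitaka fibration. Then $B$ is big over $Z$. So the general fiber is of Fano type, and hence rationally connected.

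Apply Proposition \ref{p-torsion} to the geometric generic fiber. We find an integer $p_1=p_1(n,\lambda)$ and a rational function $h$ such that $p_1N-\ddiv(h)$ is vertical. This divisor is also $\Q$-linearly equivalent to the pullback of an ample $\Q$-divisor. A rational function without horizontal zeros or poles comes from $Z$, so we have an equality of divisors
$$p_1N-\ddiv(h)=f^*N_Z,$$
where $N_Z$ is an ample $\Q$-divisor. If $Z$ is a point we are done.

Otherwise let $(Z,B_Z)$ be given by Lemma \ref{l-cbf}. By Proposition \ref{p-descent}, a fixed multiple $p_2N_Z$ satisfies (I1) on $(Z,B_Z)$ with a bounded constant. We may assume that $p_2\geq2$. To check (I2), let $D$ be a prime divisor on $Z$. Let $S$ be a prime divisor on $X$ dominating $D$, and let $\mu$ be its multiplicity in $f^*D$ over the generic point of $D$. Then $\mu\ord_DN_Z$ is an integer, and $a(D,Z,B_Z)\leq a_Z(D)\leq1/\mu$. So (I2) holds.

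The divisor $p_2N_Z-(K_Z+B_Z)\equiv\big(p_2-\frac1{bp_1}\big)N_Z$ is ample. We add it to the boundary by Lemma \ref{l-basic}(2), and then apply Theorem \ref{t-main}. Thus $|p_3N_Z|$ is birational for some $p_3=p_3(n,\lambda)$. Sections of $\lfloor p_3N_Z\rfloor$ pull back to sections of $p_3p_1N$, so we may take $m=p_1p_3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-iitaka}]
Case (2) is Theorem \ref{t-general} with $\lambda=1$. In case (1) we may assume that $B$ is a $\Q$-divisor, as in the proof of Theorem \ref{t-big}. Write $B\sim_\Q H+E$ with $H$ ample and $E\geq0$. For small rational $\tau>0$, replace $B$ by $(1-\tau)B+\tau E+H'$, where $H'$ is a general effective divisor $\Q$-linearly equivalent to the ample divisor $\tau H+N-(K_X+B)$. The new pair is klt, its boundary is big, and $K_X+B\sim_\Q N$. We have $\kappa(N)\geq0$ by \cite{BCHM10}, so case (2) applies.
\end{proof}

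\begin{proof}[Proof of Corollary \ref{c-spec}]
Suppose that $\delta\leq\tau=\tau(X,B)<1$. Then $K_X+B$ is big. By Theorem \ref{t-big}, $K_X+(n+1)m(K_X+B)$ is pseudo-effective. Hence $\tau\leq1-\epsilon$, where $\epsilon=1/((n+1)m+1)$. Since $X$ is smooth, $(X,\tau B)$ is $\epsilon$-lc.

Lemma \ref{l-mfs} gives a Mori fiber space whose general fiber $F$ is an $\epsilon$-lc Fano variety with $K_F+\tau B_F\equiv0$. By Theorem \ref{t-bab}, the smooth locus of $F$ contains a curve $\gamma$ with $-K_F\cdot\gamma$ bounded. Both $-K_F\cdot\gamma$ and $B_F\cdot\gamma$ are positive integers, and $\tau\geq\delta$ is their ratio. So there are only finitely many possibilities for $\tau$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-cone}]
Put $a=a(E,X,0)<1$ and
$$\Delta=\sum_D\Big(1-\frac1{\den(\ord_DL)}\Big)D.$$
By the usual description of graded rings, $(S,\Delta)$ is klt and $-(K_S+\Delta)\sim_\Q aL$. Thus $N=K_S+\Delta+L\equiv(1-a)L$ is ample. It satisfies (I2) on $(S,\Delta)$ with $\lambda=1$.

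Let $w$ be a prime divisor over $S$. Put $j=\lfloor w(L)\rfloor+1$ and $\theta=j-w(L)\in(0,1]$. Assigning the value $w(h)+kj$ to a section $h$ of degree $k$ defines a prime divisor over the vertex, different from $E$. Its log discrepancy is $a(w,S,\Delta)+a\theta$, which is at least $1$ by hypothesis. Since $w(N)\equiv-a(w,S,\Delta)-\theta$ modulo $\Z$, we get
$$d_w(N)=\{a(w,S,\Delta)+\theta\}\leq a(w,S,\Delta)+\theta-1\leq a(w,S,\Delta).$$
So $N$ is $1$-integral. By Lemma \ref{l-basic}(2) with $H=L$, and by Theorem \ref{t-main}, $|mN|$ is birational for some $m=m(n)$. Hence $K_S+\Delta+nmN\equiv(nm(1-a)-a)L$ is pseudo-effective. Therefore $a\leq1-1/(nm+1)$.
\end{proof}

\end{document}
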